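\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\ev}[1]{\langle #1\rangle}

\title{Local Moments and Kondo Screening\\ in the Pseudogap Anderson Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A magnetic impurity in a semimetal is commonly described by the Anderson model
with a hybridization that vanishes like $|\lambda|^r$ at the Fermi level.
Numerical work from the 1990s predicts that, at particle-hole symmetry, Kondo
screening is possible only for $r<1/2$. We prove this prediction. For $r>1/2$
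the impurity has a nonzero local moment at every repulsion $U>0$. For $0<r<1/2$
its susceptibility is finite at small $U$ and a local moment exists at large
$U$, so there is a quantum phase transition. For $r=1/2$ the susceptibility is
always infinite. The main tool is a correlation inequality which yields a closed
differential inequality in $U$ for the self-energy. The results apply to an
impurity in undoped graphene.
\end{abstract}

\section{Introduction}

The moment of a magnetic impurity in a metal is screened at low energies by the
conduction electrons. Withoff and Fradkin \cite{WF} asked what remains of this
Kondo effect in a host whose density of states vanishes like $|\lambda|^r$ at the
Fermi level. The host enters through a single measure $\mu$ on $\mathbb R$, the
hybridization measure. We assume that $\mu$ is finite, even and compactly
supported, and that for some $r>0$
\begin{equation}\label{pseudo}
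C^{-1}\lambda^{1+r}\le\mu([-\lambda,\lambda])\le C\lambda^{1+r},\qquad 0<\lambda\le1 .
\end{equation}
The one-particle operator is $J(x\oplus f)=\int f\,d\mu\oplus(\lambda f+x)$ in
$\mathfrak h=\mathbb C\oplus L^2(\mu)$. In the basis formed by the impurity
orbital $e_0$ and the orthonormal polynomials $e_1,e_2,\dots$ of $\mu$, it is a
Jacobi matrix with zero diagonal and bounded entries $t_k=\ev{e_{k-1},Je_k}>0$.
The symmetric Anderson Hamiltonian on the sites $0,\dots,n$ is
\begin{equation}\label{ham}
H_n(U,h)=\sum_{\sigma=\uparrow,\downarrow}\sum_{k=1}^n
t_k\bigl(c_{k-1,\sigma}^*c_{k\sigma}+c_{k\sigma}^*c_{k-1,\sigma}\bigr)
+U(N_\uparrow-\tfrac12)(N_\downarrow-\tfrac12)-hS,
\end{equation}
where $N_\sigma=c_{0\sigma}^*c_{0\sigma}$ and $S=(N_\uparrow-N_\downarrow)/2$. We
always take $n$ odd, so that no spin is forced by the parity of the chain. If
$E_n(U,h)$ is the lowest eigenvalue, then
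\[
\Phi(U,h)=\lim_{n\to\infty}\bigl(E_n(U,0)-E_n(U,h)\bigr)
\]
exists for $U\ge0$, see Corollary~\ref{limit}. The \emph{local moment} and the
\emph{local susceptibility} at zero temperature are
\[
m(U)=\lim_{h\downarrow0}\frac{\Phi(U,h)}h,\qquad
\chi(U)=\limsup_{h\downarrow0}\frac{2\Phi(U,h)}{h^2}.
\]
We call the impurity \emph{screened} if $\chi(U)<\infty$. This implies $m(U)=0$.

Scaling and large-$N$ arguments led in \cite{WF} to the prediction of a
transition between a screened phase and a local moment phase. Numerical
renormalization group calculations for the Kondo and Anderson models
\cite{CJ,In,BPH,GI} then indicated that at particle-hole symmetry the screened
phase disappears at $r=1/2$. Glossop and Logan \cite{GL} argued that perturbation
theory in $U$ is inapplicable for $1/2<r<1$. Fritz and Vojta \cite{FV} obtained
the expected flow diagram from formal expansions around special values of $r$;
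see \cite{CH} for a recent discussion. We know of no proof of this phase diagram.
The rigorous analysis of the Kondo effect in \cite{BGJ} concerns a hierarchical
model of a metallic host.

Our main result, Theorem~\ref{main}, states that
\begin{equation}\label{mainintro}
m(U)>0\qquad\text{for all } U>0\ \text{ if }\ r>\tfrac12 .
\end{equation}
For every $r>0$ we obtain $m(U)>0$ when $U>8\int|\lambda|^{-1}d\mu$
(Theorem~\ref{strong}), and for $r<1/2$ we obtain $\chi(U)<\infty$ when $U$ is
small (Theorem~\ref{weak}). A screened phase therefore exists for $r<1/2$, and it
exists for no other $r$ (Corollary~\ref{diagram}). At $r=1/2$ and small $U$ we
prove $\chi(U)=\infty$, but not the stronger prediction $m(U)>0$. We do not study
the behavior near the transition.

The value $1/2$ is suggested by power counting, since the free model is unstable
under the interaction when $r>1/2$. The difficulty in \eqref{mainintro} is to
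show that the instability does not end in an intermediate regime, where the
self-energy $\Sigma$ stays comparable to the hybridization at all small energies.
We exclude this by means of the inequality
\[
U\frac{d}{dU}\int a\,d\mathfrak m\ \ge\ 2\int a(1-a)\,d\mathfrak m,\qquad a=\Sigma g .
\]
Here $g$ is the impurity Green function of a finite chain, and $\mathfrak m$ is
an explicit probability measure on imaginary frequencies. Equality would hold if
$\Sigma$ were exactly proportional to $U^2$. The inequality thus converts second
order perturbation theory into a lower bound which is valid for all $U$.

Section~\ref{finite} collects the facts on Weyl solutions, Griffiths inequalities
and the self-energy that we need. In Section~\ref{growth} the differential
inequality is proved and integrated. Section~\ref{lm} treats the local moment
phase and ends with two examples. Section~\ref{sc} treats the screened phase.

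\medskip\noindent
\textbf{Notations.} Scalar products are linear in the second entry, and
$x\wedge y=|x\rangle\langle y|-|y\rangle\langle x|$. The restriction of $J$ to the
sites $0,\dots,n$ is $J_n$. The positive constants $c,C$ may change from line to
line. For functions of a large parameter $Y$ we write $f\lessapprox f'$ if
$f\le C(\log Y)^Cf'$, and $f\approx f'$ if this holds in both directions.

\section{Finite chains and their Weyl functions}\label{finite}

In this section we express the bond expectations of a finite chain through its
Weyl solution and its self-energy. Unless $\mu$ is mentioned, $t_1,\dots,t_n$ are
arbitrary positive numbers, with $n$ odd.

\subsection{Jacobi matrices and strings}

We use the coordinates of a Stieltjes string. Put $\ell_0=1$ and
$\ell_{j-1}\ell_j=t_j^{-2}$. Let $X_j$ and $Y_j$ be the sums of the $\ell_i$,
$0\le i\le j$, over even and over odd $i$, respectively. For $\omega>0$ the
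\emph{Weyl solution} is defined by
\begin{equation}\label{weyl}
v_{j-1}=v_{j+1}+\omega\ell_jv_j\quad(0\le j\le n),\qquad v_0=1,\quad v_{n+1}=0 .
\end{equation}
It is nonnegative, and $v_{j+2}\le v_j$. Moreover $v_1$ is the $n$-th convergent
$\Delta_n(\omega)$ of the continued fraction
$t_1^2/(\omega+t_2^2/(\omega+\cdots))$. If $\rho$ is the spectral measure of
$|J_n|$ at $e_0$, then
\begin{equation}\label{free}
g^0(\omega):=\frac1{v_{-1}}=\frac1{\omega+\Delta_n(\omega)}
=\int\frac{\omega\,d\rho(\lambda)}{\lambda^2+\omega^2}.
\end{equation}
Every function $f$ with an integral representation of this type satisfies
\begin{equation}\label{harnack}
|\omega f'(\omega)|\le f(\omega),
\end{equation}
that is, $\omega f$ is nondecreasing and $f/\omega$ is nonincreasing.

Let $P_j,Q_j$ solve $y_{j+1}=y_{j-1}+\omega\ell_jy_j$ with $(P_{-1},P_0)=(0,1)$ and
$(Q_{-1},Q_0)=(1,0)$. A sequence $y_j$ solves this recursion if and only if
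$(-1)^jy_j$ solves the one in \eqref{weyl}. Constancy of the Wronskian gives
\begin{equation}\label{wronski}
Q_jv_{j+1}+Q_{j+1}v_j=1,\qquad v_n=1/Q_{n+1},\qquad g^0=Q_{n+1}/P_{n+1}.
\end{equation}

\begin{lem}\label{string}
{\rm(i)} For even $j\ge2$ one has $\omega Y_jv_{j-1}\le1-v_j\le\omega Y_jv_1$.

{\rm(ii)} For $0\le i\le j\le n$ and $D=1+\omega^2(X_j-X_{i-1})(Y_j-Y_{i-1})$ one has
\[
v_{i-1}v_i\ge D\,v_jv_{j+1},\qquad Q_jQ_{j+1}\ge D\,Q_{i-1}Q_i .
\]
\end{lem}

\begin{proof}
For (i), sum \eqref{weyl} over the odd indices below $j$. For (ii), list two
consecutive values with the even index first. In both recursions the transfer
matrix $T$ across the sites $i,\dots,j$ is a product of unipotent triangular
matrices with off-diagonal entries $\omega\ell_k$, upper or lower according to the
parity of $k$. Hence its entries are nonnegative and
$T_{11}T_{22}=1+T_{12}T_{21}\ge D$.
\end{proof}

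Now let the $t_k$ come from $\mu$. By Markov's theorem
\[
\Delta_n(\omega)\to\Delta(\omega)=\int\frac{\omega\,d\mu(\lambda)}{\lambda^2+\omega^2}.
\]
The odd convergents lie above $\Delta$ and the even ones below. The Weyl solutions
converge as well, and their limit, again denoted by $v_j$, satisfies
Lemma~\ref{string}. For $r\le1$ and $\omega\le1$, \eqref{pseudo} gives
\begin{equation}\label{delta}
c\,\omega^r\le\Delta(\omega)\le C\omega^r,
\end{equation}
with an additional factor $\log(2/\omega)$ on the right if $r=1$. We set
\[
\alpha=\frac{1-r}{1+r},\qquad \Lambda(Y)=Y^{-1/(1+r)}=Y^{-(1+\alpha)/2}.
\]

\begin{lem}\label{scales}
Let $0<r\le1$. Then $Y_j\to\infty$, and the infinite chain has the following
properties.
\begin{itemize}
\item[\rm(i)] There is $\omega_Y\approx\Lambda(Y)$ such that, for even $j$ with
$Y_j\le2Y$, one has $v_j\ge1/2$ on $(0,\omega_Y]$ and $X_j\lessapprox Y^\alpha$.
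\item[\rm(ii)] $X_jY_j\ge c\,\Lambda(Y_j)^{-2}$ for large odd $j$.
\item[\rm(iii)] $v_{k-1}=\omega\sum_{j\ge k,\ j\ \mathrm{even}}\ell_jv_j$ for even $k$.
\end{itemize}
\end{lem}

\begin{proof}
For $Y\ge\ell_1$ define $\omega_Y$ by $\omega_Y\Delta(\omega_Y)=1/(4Y)$. Then
$v_j\ge1/2$ follows from Lemma~\ref{string}(i). Summing \eqref{weyl} over even
indices gives $\omega_Y+\Delta(\omega_Y)\ge\omega_YX_j/2$. With \eqref{delta} this
proves (i). It also shows that $X_j$ is bounded if $Y_j$ is. That is impossible
since $\ell_{j-1}\ell_j\ge c$, so $Y_j\to\infty$.

For odd $j$ we have $v_j\le1/(\omega Y_j)\to0$, which yields (iii) and the bound
$\Delta(\omega)\le\omega X_j+1/(\omega Y_j)$. At $\omega=(X_jY_j)^{-1/2}$ the latter
gives $c\,\omega^{1+r}\le2/Y_j$, which is (ii).
\end{proof}

\subsection{Majorana operators and Griffiths inequalities}

As in \cite{BHZ} we write the model in terms of Majorana operators, that is,
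anticommuting self-adjoint involutions $\gamma_j^a$, $a=1,\dots,4$. Define them by
\[
c_{j\uparrow}=\tfrac12(-i)^j(\gamma_j^1+i\gamma_j^2),\qquad
c_{j\downarrow}=\tfrac12(-i)^j(\gamma_j^4+i\gamma_j^3).
\]
With $B_k^a=i\gamma_{k-1}^a\gamma_k^a$, $s_1=i\gamma_0^1\gamma_0^2=2N_\uparrow-1$,
$s_2=i\gamma_0^3\gamma_0^4=1-2N_\downarrow$ and $B_0=s_1s_2$ we have
\begin{equation}\label{majorana}
H_n=-\sum_{a=1}^4\sum_{k=1}^n\frac{t_k}2B_k^a-\frac U4B_0-\frac h4(s_1+s_2).
\end{equation}
In the list $B_n^1,\dots,B_1^1,s_1,B_1^2,\dots,B_n^2$ neighbors anticommute and all
other pairs commute. A Jordan--Wigner transformation turns the list into
$\sigma_0^x,\sigma_0^z\sigma_1^z,\sigma_1^x,\dots,\sigma_n^x$. It does the same for
$a=3,4$ on a second spin chain, and it turns each $\gamma_j^a$ into a product of
Pauli matrices, up to a sign.

Thus the $B_k^a$ with $k$ odd are of the form $\sigma^x$, and we call them
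\emph{$x$-terms}. The operators $s_1,s_2,B_0$ and the $B_k^a$ with $k$ even are
products of $\sigma^z$, and we call them \emph{$z$-terms}. By the
Perron--Frobenius theorem the ground state $\Omega$ is simple for all real $U,h$,
even if some $t_k$ with $k$ even vanish. We write $K=H_n-E_n$,
$\Pi=|\Omega\rangle\langle\Omega|$, $\ev V=\ev{\Omega,V\Omega}$ and
\[
\ev{V;V'}_\tau=\ev{V\Omega,e^{-\tau K}V'\Omega}-\ev V\ev{V'},\qquad
T_\tau W=e^{-\tau K}We^{-\tau K}.
\]
Whenever the four matrix elements on the right are real,
\begin{equation}\label{wedge}
\tfrac12\Tr\bigl((x\wedge y)^*\,T_\tau(x'\wedge y')\bigr)
=\ev{x,e^{-\tau K}x'}\ev{y,e^{-\tau K}y'}-\ev{x,e^{-\tau K}y'}\ev{y,e^{-\tau K}x'} .
\end{equation}
Let $V,V'$ be terms, and let $-\lambda V'$ be the part of $H_n$ containing $V'$.
Since $[V,\Pi]=V\Omega\wedge\Omega$, formula \eqref{wedge} and first order
perturbation theory give
\begin{equation}\label{response}
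\ev{V;V'}_\tau=\tfrac12\Tr\bigl([V,\Pi]^*\,T_\tau[V',\Pi]\bigr),\qquad
\partial_\lambda\ev V=2\int_0^\infty\ev{V;V'}_\tau\,d\tau .
\end{equation}
The \emph{monomials} $\prod_{i\in A}\sigma_i^z\prod_{i\in A'}\sigma_i^x$ form an
orthogonal basis of the space of operators. The next lemma is a form of the
Griffiths--Ginibre inequalities, cf.\ \cite{Gi,Mi}.

\begin{lem}\label{gks}
Let $U,h\ge0$. In the basis of monomials, $T_\tau$ has nonnegative entries. The
coefficients of $[V,\Pi]$ are nonnegative for a $z$-term $V$ and nonpositive for an
$x$-term $V$. The expectation of a $z$-term is nondecreasing in $U$, $h$ and the
$t_k$ with $k$ even, and nonincreasing in the $t_k$ with $k$ odd.
\end{lem}

\begin{proof}
Left multiplication by a $z$-term $V$ permutes the monomials, and right
multiplication is the same permutation up to signs. So the maps
$W\mapsto VW\pm WV$ have nonnegative entries. For an $x$-term the same holds for
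$W\mapsto WV\pm VW$. Hence $T_\tau$ has nonnegative entries, and
$\Pi=\lim_{\tau\to\infty}T_\tau I$ has nonnegative coefficients. The claim on
$[V,\Pi]$ follows, and \eqref{response} gives the monotonicity.
\end{proof}

\begin{cor}\label{limit}
For $U\ge0$ the differences $E_n(U,0)-E_n(U,h)$ increase with $n$ to a limit
$\Phi(U,h)$, which is even and convex in $h$. The functions $\Phi$, $m$ and $\chi$
are nondecreasing in $U$.
\end{cor}

\begin{proof}
The differences are even and convex in $h$, and for $h\ge0$ their derivative is
$\ev S\le1/2$. Apply Lemma~\ref{gks} to $\ev S$, noting that $t_{n+1}=0$ decouples
$H_n$ from the rest of a longer chain.
\end{proof}

\subsection{The self-energy}

Let $h=0$ and $U>0$. We drop the index $a=1$ and put
\[
\gamma_{-1}=-\gamma_0^2s_2,\quad t_0=U/2,\quad \ell_{-1}=t_0^{-2},\quad
\varphi_j=i^j\gamma_j\Omega,\quad F_{jk}(\tau)=\ev{\varphi_j,e^{-\tau K}\varphi_k}.
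\]
Then $\gamma_{-1},\dots,\gamma_n$ are Majorana operators and
$B_0=i\gamma_{-1}\gamma_0$. By fermion parity $\varphi_j\perp\Omega$, so $F_{jk}$
decays exponentially. Let $\widehat F_{jk}(\omega)$ be
$\int_0^\infty F_{jk}\sin(\omega\tau)\,d\tau$ if $k-j$ is even and
$\int_0^\infty F_{jk}\cos(\omega\tau)\,d\tau$ if $k-j$ is odd. With the spectral
measure $\nu_n$ of $K$ at $\varphi_0$, the impurity Green function is
\[
g(\omega)=\widehat F_{00}(\omega)=\int\frac{\omega\,d\nu_n(E)}{E^2+\omega^2}.
\]

\begin{lem}\label{self}
The $F_{jk}$ are real. There is a probability measure $\vartheta$ on $[0,\infty)$
such that
\[
g=\frac1{\omega+\Delta_n+\Sigma},\qquad
\Sigma(\omega)=\frac{U^2}4\int\frac{\omega\,d\vartheta(\lambda)}{\lambda^2+\omega^2},
\]
and $\vartheta\to\rho*\rho*\rho$ weakly as $U\downarrow0$. For $-1\le j\le k\le n$
with $k\ge0$,
\begin{equation}\label{green}
\widehat F_{jk}=(-1)^{\lfloor(k-j)/2\rfloor}\sqrt{\ell_j\ell_k}\;g\,(P_j+\Sigma Q_j)\,v_k ,
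\end{equation}
and for $1\le k\le n$,
\begin{equation}\label{bond}
\ev{B_k}=\frac2{\pi t_k}\int_0^\infty\bigl(Q_{k-1}v_k-(-1)^kg\,v_{k-1}v_k\bigr)\,d\omega .
\end{equation}
\end{lem}

\begin{proof}
Commuting \eqref{majorana} with $\gamma_j$ gives
\begin{equation}\label{eom}
K\varphi_j=t_j\varphi_{j-1}+t_{j+1}\varphi_{j+1}\quad(0\le j\le n),\qquad\varphi_{n+1}=0 .
\end{equation}
So each $\varphi_j$ is a real polynomial in $K$ applied to $\varphi_n$, and $F_{jk}$
is real. For distinct $j,k$ of equal parity,
$F_{jk}(0)=\pm\ev{\gamma_j\gamma_k}$ is also purely imaginary, hence zero. The
vectors $\psi_j=2^{-1/2}(\varphi_j\oplus(-1)^j\varphi_j)$, $-1\le j\le n$, are
therefore orthonormal, and they satisfy \eqref{eom} with
$\mathcal K=K\oplus(-K)$ in place of $K$.

Thus $\mathcal K$ consists of $J_n$, acting in the span of $\psi_0,\dots,\psi_n$,
and a self-adjoint operator $\mathcal K'$ in the orthogonal complement. The two are
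coupled only by the entry $t_0$ between $\psi_0$ and $\psi_{-1}$. Exchanging the
summands of $K\oplus(-K)$ shows that the spectral measure of $\mathcal K'$ at
$\psi_{-1}$ is even. Let $\vartheta$ be that of $|\mathcal K'|$. By the Schur
complement formula, the compression of $(\mathcal K-i\omega)^{-1}$ to the span is
\[
\bigl(J_n-i\Sigma(\omega)|e_0\rangle\langle e_0|-i\omega\bigr)^{-1}.
\]
This is the description of a subsystem by an energy dependent dissipative
operator, cf.\ \cite[Section 4.2]{BMN}. Inverting the tridiagonal matrix we obtain
\[
\ev{\psi_j,(\mathcal K-i\omega)^{-1}\psi_k}
=i^{1+j-k}\sqrt{\ell_j\ell_k}\;\frac{(P_j+\Sigma Q_j)\,v_k}{\omega+\Delta_n+\Sigma},
\qquad 0\le j\le k .
\]
The relation $\mathcal K\psi_0=t_0\psi_{-1}+t_1\psi_1$ extends this to $j=-1$. The
left side equals $i\widehat F_{jk}$ for $k-j$ even and $\widehat F_{jk}$ for $k-j$
odd. This proves the formula for $g$ and \eqref{green}.

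We have $g(P_j+\Sigma Q_j)=Q_j+(-1)^jgv_j$, since both sides solve the same
recursion and agree for $j=-1,0$. As $\ev{B_k}=F_{k-1,k}(0)$, Fourier inversion
gives \eqref{bond}. Finally, $\mathcal K$ and the $\psi_j$ are continuous at
$U=0$. There the coupling vanishes, and Wick's rule gives $F_{-1,-1}=F_{00}^3$.
This identifies the limit of $\vartheta$.
\end{proof}

\section{Growth of the self-energy with the interaction}\label{growth}

In this section $h=0$ and the finite chain is arbitrary. All constants are
absolute; in particular they do not depend on $n$ or on the $t_k$.

\subsection{A differential inequality}

In planar Ising models a truncated energy correlation equals a determinant of
fermionic two-point functions; see \cite{ADTW} for such Pfaffian relations. In the
interacting model \eqref{majorana} one half of this identity survives.

\begin{prop}\label{riccati}
For all $U>0$,
\[
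-U\frac d{dU}\int_0^\infty g\,v_{n-1}v_n\,d\omega\ \ge\
2\int_0^\infty\Sigma g^2\,v_{n-1}v_n\,d\omega .
\]
\end{prop}

\begin{proof}
By Lemma~\ref{gks} and \eqref{response}, expansion in monomials writes
$-\ev{B_n;B_0}_\tau$ as a sum of nonnegative numbers. Conjugation by a $\gamma_j$
multiplies each monomial by a sign. The sum therefore cannot increase if we
conjugate the two commutators, even by different Majorana operators, or change its
overall sign. Now $\gamma_{k-1}B_k=i\gamma_k$ implies
\[
\gamma_{k-1}[B_k,\Pi]\gamma_{k-1}=\varphi_k\wedge\varphi_{k-1},\qquad 0\le k\le n .
\]
Taking $k=n$ and $k=0$ and using \eqref{wedge}, we get
\begin{equation}\label{wick}
-\ev{B_n;B_0}_\tau\ \ge\ F_{0,n}(\tau)F_{-1,n-1}(\tau)-F_{-1,n}(\tau)F_{0,n-1}(\tau).
\end{equation}
Apply Parseval's identity for the cosine transform to the first product and for
the sine transform to the second. By \eqref{green}, the integral of the right side
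over $\tau>0$ is
\[
\frac4{\pi t_0t_n}\int_0^\infty\Sigma g^2v_{n-1}v_n\,d\omega .
\]
By \eqref{response}, $U\partial_U\ev{B_n}=t_0\int_0^\infty\ev{B_n;B_0}_\tau\,d\tau$.
It remains to insert \eqref{bond}, in which only $g$ depends on $U$.
\end{proof}

\subsection{A lower bound for the self-energy}

Let $\lambda_i$ be the positive eigenvalues of $J_n$, and put
$\kappa^{-2}=\sum_i\lambda_i^{-2}$. Then $P_{n+1}=\prod_i(1+\omega^2/\lambda_i^2)$.
By the recursion, the coefficient of $\omega^2$ in $P_{n+1}$ is the sum of
$\ell_i\ell_j$ over even $i$ and odd $j>i$. Hence
\begin{equation}\label{kappa}
(X_nY_n)^{-1/2}\le\kappa\le\min_i\lambda_i .
\end{equation}
Using Lemma~\ref{self}, we define
\begin{equation}\label{bzero}
b(U)=\kappa Y_n\Sigma(\kappa),\qquad
b_0=\lim_{U\downarrow0}\frac{b(U)}{U^2}
=\frac{Y_n}4\int\frac{\kappa^2\,d(\rho*\rho*\rho)(\lambda)}{\kappa^2+\lambda^2}.
\end{equation}

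\begin{thm}\label{lower}
There are absolute constants $c,\eta>0$ such that
\[
1+\Sigma(\kappa)g^0(\kappa)\ge c\,(b_0U^2)^\eta\qquad\text{for all }U>0 .
\]
\end{thm}

\begin{proof}
Put $x=\omega/\kappa$, $P=P_{n+1}$ and $R=Q_{n+1}/(\omega Y_n)$. The polynomial $R$
has nonnegative coefficients and $R(0)=1$. Since $g^0/\omega=Y_nR/P$ is
nonincreasing,
\[
1\le R\le P,\qquad 1+x^2\le P\le e^{x^2},\qquad
x\,\partial_xP/P\ge2x^2/(1+x^2).
\]
By \eqref{weyl} and \eqref{wronski}, $g^0v_{n-1}v_n$ is a constant multiple of
$w=1/(PR)$, and $c\le\int_0^\infty w\,dx\le C$. Let $\mathfrak m$ be the
probability measure proportional to $w\,dx$. Put $a=\Sigma g=1-g/g^0$ and
$\bar a=\int a\,d\mathfrak m$. Proposition~\ref{riccati} reads
\begin{equation}\label{logistic}
U\partial_U\bar a\ge2\int a(1-a)\,d\mathfrak m .
\end{equation}
We have $a/(1-a)=\Sigma g^0$. By \eqref{harnack} this is at most
$b\max(1,x^2)R/P\le bR$ for all $x$, and at least $bx^2/e$ for $x\le1$. Integrating
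over $[1/2,1]$, we find
\begin{equation}\label{ab}
\bar a\ge c\min(b,1),\qquad 1-\bar a\ge c/(1+b).
\end{equation}

We first follow $\bar a$ while it is small. Since $a^2\le a^{5/4}$ and
$R^{5/4}w\le(1+x^2)^{-3/4}$,
\[
\int a^2\,d\mathfrak m\le C\min(b,1)^{5/4}\le C_1\bar a^{5/4}.
\]
So \eqref{logistic} gives $U\partial_U\bar a\ge2\bar a-2C_1\bar a^{5/4}$, which says
that $U^{1/2}(\bar a^{-1/4}-C_1)$ is nonincreasing. Here the exact constant $2$ is
essential. By \eqref{ab} the limit of this quantity at $U=0$ is at most
$Cb_0^{-1/4}$. Consequently $\bar a\ge c$ for all $U\ge U_*:=b_0^{-1/2}$.

Next we follow $1-\bar a$. For $x\le2$ we have $\int_0^xw\le e^8xw(x)$. For $x\ge2$
we have $\int_x^\infty w\le\frac53xw(x)$, because $x\,\partial_xw/w\le-8/5$ there.
Also $x|\partial_xa|\le2a(1-a)$ by \eqref{harnack}. Fubini's theorem now yields
\[
\int(a-\bar a)^2d\mathfrak m\le\int\bigl|a-a|_{x=2}\bigr|\,d\mathfrak m
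\le C\int x|\partial_xa|\,d\mathfrak m\le C\int a(1-a)\,d\mathfrak m .
\]
Adding $\int a(1-a)\,d\mathfrak m$ to both sides shows
$\bar a(1-\bar a)\le C\int a(1-a)\,d\mathfrak m$. Hence, for some $\eta>0$ and all
$U\ge U_*$, we have $U\partial_U\bar a\ge2\eta(1-\bar a)$, and so
$1-\bar a\le(U_*/U)^{2\eta}$. For these $U$ the assertion follows from \eqref{ab}
and $\Sigma(\kappa)g^0(\kappa)\ge b/e$. For $U<U_*$ it is trivial.
\end{proof}

\section{The local moment phase}\label{lm}

We return to the chain determined by $\mu$ and fix $U>0$. First we show that an
infrared condition on the Green function implies $m(U)>0$. Then we verify this
condition for $r>1/2$, and for large $U$.

\subsection{Ground states in the Fock representation}

Let $\mathfrak A$ be the CAR algebra over $\mathfrak h\otimes\mathbb C^2$. Consider
the irreducible Fock representation in whose vacuum exactly the negative energy
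states of $L^2(\mu)$ are filled. In it the Hamiltonian $H(U,h)$ is the energy
$d\Gamma(|\lambda|)$ of the particles and holes plus the bounded terms of
\eqref{ham} that involve the site $0$.

Extend the ground states of $H_n(U,0)$ to states $\varpi_n$ on $\mathfrak A$. Pass
to a subsequence along which $\varpi_n\to\varpi$ in the weak$^*$ sense and
$\nu_n\to\nu$ vaguely on $[0,\infty)$. In this section $g$ denotes the limit
$\int\omega(E^2+\omega^2)^{-1}d\nu(E)$ of the Green functions, and
\[
\mathcal N=\iint\frac{d\nu(E)\,d\mu(\lambda)}{E^2+\lambda^2}.
\]
The next proof combines the pull-through method, familiar from the spin-boson
model \cite{Sp}, with Lieb's spin reflection positivity \cite{L2}.

\begin{prop}\label{criterion}
If $\mathcal N<\infty$, then $H(U,0)$ has a normalized ground state $\Psi$ with
$m(U)\ge\ev{\Psi,S\Psi}>0$.
\end{prop}

\begin{proof}
\emph{Step 1: $\varpi$ is given by a density matrix.} Let $J_n'$ be the restriction
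of $J$ to the sites $1,\dots,n$, and let $\mu_n$ be its spectral measure at
$t_1e_1$. Then $\mu_n\to\mu$ weakly. For either spin, the annihilator $c_\lambda$
of an eigenmode with $\lambda>0$ satisfies, with a suitable phase,
\[
(K+\lambda)c_\lambda\Omega=-\mu_n(\{\lambda\})^{1/2}c_0\Omega .
\]
By symmetry the four vectors $\gamma_0^a\Omega$ have the same spectral measure
$\nu_n$. Hence
$\ev{c_\lambda^*c_\lambda}\le\mu_n(\{\lambda\})\int(E^2+\lambda^2)^{-1}d\nu_n$.

Let $0\le\phi\le1$ be continuous with compact support in $(0,\infty)$, and let
$f_1,\dots,f_q$ be orthonormal in $L^2(\mu)$. Then
\[
\sum_i\varpi_n\bigl(c^*(\phi(J_n')f_i)\,c(\phi(J_n')f_i)\bigr)
\le\iint\frac{\phi(\lambda)^2\,d\nu_n(E)\,d\mu_n(\lambda)}{E^2+\lambda^2}.
\]
We let $n\to\infty$ and then $\phi\uparrow1$, and argue in the same way for holes.
The expected number of particles and holes in $\varpi$ is then finite. So the
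number operator is densely defined in the GNS representation of $\varpi$, and
$\varpi$ is given by a density matrix $\varrho$ in the Fock representation
\cite[Theorem 5.2.14]{BR}.

\emph{Step 2: there is a ground state.} Let $A\in\mathfrak A$ be local. Since
$J_n\to J$ strongly, the Dyson series shows that
$e^{itH_n(U,h)}Ae^{-itH_n(U,0)}$ converges in norm to $e^{itH(U,h)}Ae^{-itH(U,0)}$.
In particular $\varpi$ is stationary. So
$\varrho=\sum p_i|\Psi_i\rangle\langle\Psi_i|$ with $p_i>0$ and
$H(U,0)\Psi_i=\mathcal E_i\Psi_i$.

By Corollary~\ref{limit}, $t\mapsto\varpi_n(A^*e^{itH_n(U,h)}Ae^{-itH_n(U,0)})$ is
the Fourier transform of a positive measure on $[-\Phi(U,h),\infty)$. By L\'evy's
continuity theorem, the spectral measure of $H(U,h)-\mathcal E_1$ at $A\Psi_1$ lives
on the same half-line. The vectors $A\Psi_1$ are dense, so
\[
H(U,h)\ge\mathcal E_1-\Phi(U,h).
\]
For $h=0$ this shows that $\Psi_1$ is a ground state. Letting $h\downarrow0$ gives
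$m(U)\ge\ev{\Psi,S\Psi}$ for every normalized ground state $\Psi$.

\emph{Step 3: some ground state is polarized.} The transformation
$c_{j\downarrow}\mapsto(-1)^jc_{j\downarrow}^*$ preserves the hopping terms and the
Fermi sea. After it, the Hilbert space is the tensor square of the Fock space
$\mathfrak F$ of one species $c_j$, and
\[
H(U,0)=K_1\otimes I+I\otimes K_1-\tfrac U4\,s\otimes s,\qquad s=2c_0^*c_0-1,
\]
where the quadratic Hamiltonian $K_1$ and $s$ are real. Let $\mathcal Q$ be $s/2$
plus the number of particles minus the number of holes in $\mathfrak F$. Its
spectrum is $\mathbb Z+\frac12$. The total charge is
$\mathcal Q\otimes I-I\otimes\mathcal Q$, and the $z$-component of the total spin is
$\frac12(\mathcal Q\otimes I+I\otimes\mathcal Q)$.

Identify vectors with Hilbert--Schmidt operators $W$ on $\mathfrak F$. The energy
form is
\[
q(W)=\Tr K_1(WW^*+W^*W)-\tfrac U4\Tr(W^*sWs).
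\]
The singular value decomposition and the Cauchy--Schwarz inequality give
$2q(W)\ge q(|W|)+q(|W^*|)$. So $|W|$ is a ground state whenever $W$ is. Starting
from a ground state with definite charge and $z$-component of spin, we obtain one
of charge zero, and hence of half-integer spin. By $SU(2)$ invariance there are
ground states of charge zero with $z$-component $\pm\frac12$. Their absolute values
are ground states $W_\pm\ge0$ supported in the sectors $\mathcal Q=\pm\frac12$.

All terms in the Dyson expansion of $e^{-\tau H(U,0)}W_\pm$ in powers of $U$ are
positive operators, and their sum is a multiple of $W_\pm$. The terms of order zero
and one show that $\ker W_\pm$ is invariant under $e^{-\tau K_1}$ and under $s$.
Since all $t_k\ne0$, repeated commutators of $K_1$ and $c_0^*c_0$ span all
$c_j^*c_k$. These act irreducibly in each sector of $\mathcal Q$. Therefore $W_\pm$
is injective on its sector.

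The matrix element of $c_{0\uparrow}^*c_{0\downarrow}$ between $W_+$ and $W_-$ is
thus $\pm\Tr(W_+c_0^*W_-c_0)\ne0$. By rotation invariance, the compression of $S$
to the ground space is nonzero and unitarily equivalent to its negative. This
provides $\Psi$.
\end{proof}

\subsection{Absence of screening for $r>1/2$}

We come to the main result. Theorem~\ref{lower} controls the self-energy of a
finite chain at its lowest frequency. The Griffiths inequalities transfer this
information to each scale of the infinite chain.

\begin{thm}\label{main}
Let $\mu$ satisfy \eqref{pseudo} with $r>1/2$. Then for every $U>0$ the operator
$H(U,0)$ has a ground state $\Psi$ with $\ev{\Psi,S\Psi}>0$, and $m(U)>0$.
\end{thm}

\begin{proof}
We show $\mathcal N<\infty$. For $r>1$ this follows from
$\int\lambda^{-2}d\mu<\infty$, so let $1/2<r\le1$. Lemma~\ref{self} and
\eqref{delta} give
\begin{equation}\label{apriori}
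g(\omega)\le\frac1{\omega+\Delta(\omega)}\le C\omega^{-r},\qquad\omega>0 .
\end{equation}
Since $\Delta(\omega)/\omega\to\infty$ as $\omega\downarrow0$, we have
$\nu(\{0\})=0$. By Lemma~\ref{scales}(iii),
\[
\mathcal N=\int\frac{\Delta(E)}E\,d\nu(E)=\sum_{j\ge2,\ j\ \mathrm{even}}\ell_j\int v_j(E)\,d\nu(E).
\]
Let $\mathcal N(Y)$ be the part of the sum with $Y\le Y_j<2Y$, and fix $\theta>0$
with $16\theta<\eta(4r-2)/(1+r)$. We claim that for large $Y$
\begin{equation}\label{block}
\mathcal N(Y)\lessapprox Y^{-\theta/2}.
\end{equation}
Summation over dyadic $Y$ then completes the proof.

\emph{Step 1: reduction to one bond.} We may assume that the block of indices in
$\mathcal N(Y)$ is nonempty. Let $k$ be its first index and $M$ the sum of its
$\ell_j$. Put $\Lambda=\Lambda(Y)$ and $\lambda=(MY)^{-1/2}$. The sum of
$\ell_jv_j(E)$ over the block is at most $M$, and also at most
$v_{k-1}(E)/E\le1/(E^2Y)$. Hence
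\[
\mathcal N(Y)\le2M\lambda\,g(\lambda).
\]
By \eqref{apriori} this is at most $C(M/Y^\alpha)^{(1+r)/2}$, which proves
\eqref{block} if $M\le Y^{\alpha-\theta}$.

From now on let $M>Y^{\alpha-\theta}$, so that $\lambda^2<Y^\theta\Lambda^2$. On
$(0,\omega_Y]$, Lemma~\ref{scales} gives $v_k\ge1/2$ and $v_{k-1}\ge\omega M/2$. By
\eqref{harnack},
\[
I:=\int_0^\infty g\,v_{k-1}v_k\,d\omega\ge\tfrac1{12}M\omega_Y^2\,g(\omega_Y),\qquad
\lambda g(\lambda)\lessapprox Y^\theta\omega_Yg(\omega_Y).
\]
Thus $\mathcal N(Y)\lessapprox Y^\theta I/\Lambda$, and it suffices to prove
\begin{equation}\label{goal}
I\lessapprox\Lambda Y^{-3\theta/2}.
\end{equation}

\emph{Step 2: comparison with a finite chain.} Put $\widetilde Y=Y^{1+4\theta}$. Let
$n$ be the first odd index with $Y_n\ge\widetilde Y$; it lies beyond the block.
Consider the chain with lengths $\ell_0,\dots,\ell_{n-1}$ and
$\tilde\ell_n=\widetilde Y-Y_{n-1}\le\ell_n$, and mark its functions by a tilde.

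This chain arises from the original chain on $0,\dots,n'$, for any odd $n'>n$, by
setting $t_{n+1}=0$ and increasing $t_n$. Since $k$ is even, neither change
increases $\ev{B_k}$, by Lemma~\ref{gks}. Writing $g'$ and $v'$ for the functions
of the longer chain, we infer from \eqref{bond} that
\begin{equation}\label{compare}
\int_0^\infty g'v'_{k-1}v'_k\,d\omega\le
\widetilde I+\int_0^\infty Q_{k-1}(v'_k-\tilde v_k)\,d\omega,\qquad
\widetilde I:=\int_0^\infty\tilde g\,\tilde v_{k-1}\tilde v_k\,d\omega .
\end{equation}
For $j\le n$ we have $v'_j-\tilde v_j=(-1)^j\delta\,Q_j$ with
$\delta=\tilde v_1-v'_1$. Continue $v'$ by one step of the modified recursion. The
resulting value $v'_{n-1}-\omega\tilde\ell_nv'_n$ is nonnegative and equals
$\delta\,\widetilde Q_{n+1}$. By the Wronskian identity it is at most $1/Q_n$. So
$\delta\ge0$, and Lemma~\ref{string}(ii) gives
\[
Q_{k-1}(v'_k-\tilde v_k)\le\frac{Q_{k-1}Q_k}{Q_n\widetilde Q_{n+1}}
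\le\frac1{1+\omega^2M\widetilde Y/2}.
\]
The integral of the right side is $C(M\widetilde Y)^{-1/2}\le C\Lambda Y^{-3\theta/2}$.
Letting $n'\to\infty$ in \eqref{compare} and using Fatou's lemma, we obtain
\begin{equation}\label{compare2}
I\le\widetilde I+C\Lambda Y^{-3\theta/2}.
\end{equation}
From $\delta\ge0$ we also get $\tilde g^0\le(\omega+\Delta)^{-1}\le C\omega^{-r}$.

\emph{Step 3: the self-energy of the finite chain.} Let $\rho$, $\kappa$ and $b_0$
refer to the modified chain, and put $\widetilde\Lambda=\Lambda(\widetilde Y)$. By
\eqref{kappa} and Lemma~\ref{scales}(i), $\kappa\gtrapprox\widetilde\Lambda$.
Moreover $\int\lambda^{-2}d\rho=\lim_{\omega\downarrow0}\tilde g^0/\omega=\widetilde Y$,
while
\[
\int_{\lambda>\omega}\lambda^{-2}d\rho\le2\tilde g^0(\omega)/\omega\le\widetilde Y/2
\qquad\text{for }\omega=C_2\widetilde\Lambda
\]
with a large constant $C_2$. Since $\rho$ is supported in $[\kappa,\infty)$, it
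follows that $\kappa\approx\widetilde\Lambda$ and
$\rho([0,C_2\widetilde\Lambda])\ge\kappa^2\widetilde Y/2$. Now \eqref{bzero} gives
\[
b_0\gtrapprox\widetilde Y(\kappa^2\widetilde Y)^3\approx\widetilde Y^{(4r-2)/(1+r)} .
\]
By Theorem~\ref{lower} and the choice of $\theta$, we have
$\widetilde\Sigma(\kappa)\tilde g^0(\kappa)\ge Y^{16\theta}$ for large $Y$. With
\eqref{harnack} this implies
\[
\tilde g/\tilde g^0=(1+\widetilde\Sigma\tilde g^0)^{-1}
\le\min\bigl(1,\ \omega^2\kappa^{-2}Y^{-16\theta}\bigr),\qquad\omega\ge\kappa .
\]
Lemma~\ref{string}(ii) and Lemma~\ref{scales}(ii) give
$\tilde g^0\tilde v_{k-1}\tilde v_k\le\min(1,C\Lambda^2/\omega^2)$. Since
$\Lambda Y^{-4\theta}\lessapprox\kappa\lessapprox\Lambda Y^{-2\theta}$, we conclude that
\[
\widetilde I\le\kappa+C\Lambda^2\kappa^{-1}Y^{-8\theta}\lessapprox\Lambda Y^{-2\theta}.
\]
Together with \eqref{compare2} this proves \eqref{goal}.
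\end{proof}

\subsection{Strong interaction}

For large $U$ we use the Simon--Lieb inequality \cite{Si,L1}. For a finite
classical Ising ferromagnet with pair couplings $\mathsf J_{uv}\ge0$ and a set of
sites $D\ni x$, it states that
\begin{equation}\label{simonlieb}
\ev{\sigma_x\sigma_y}\le\ev{\sigma_x\sigma_y}_D
+\sum_{u\in D,\ v\notin D}\ev{\sigma_x\sigma_u}_D\,\mathsf J_{uv}\,\ev{\sigma_v\sigma_y}.
\end{equation}
Here $\ev\cdot_D$ refers to the model restricted to $D$, and the first term is
absent if $y\notin D$. Nonnegative fields outside $D$ are covered by adding a ghost
spin.

\begin{thm}\label{strong}
Let $r>0$ and $U>8\int|\lambda|^{-1}d\mu$. Then the conclusions of
Theorem~\ref{main} hold.
\end{thm}

\begin{proof}
We may assume $r\le1$. Put $\sigma^z_{a,i}=\prod_{k>2i,\ k\ \mathrm{odd}}B_k^a$ for
$0\le i\le(n-1)/2$. The products $\sigma^z_{a,0}\sigma^z_{a',0}$ commute with
$H_n(U,0)$. They are products of $x$-terms, so they fix the positive vector $\Omega$.

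On their joint fixed space, which has dimension $2^{2n-1}$, write $\sigma_0^z$ for
the common value of the $\sigma^z_{a,0}$. Put $\sigma_0^x=B_0$ and
$\sigma^x_{a,i}=B_{2i}^a$ for $i\ge1$. These are the Pauli matrices of $2n-1$ new
spins. In terms of them $H_n(U,0)$ is a ferromagnetic transverse field Ising model
on a star with four legs, with a positive longitudinal field at the end of each
leg. For the relation of such stars to impurity models see \cite{Ts}.

Conjugation by $\gamma_0$ and then by $\sigma_0^z$ changes only the sign of the term
$B_1^1$ in $H_n$. In the $\sigma^x$ basis, $\Omega$, $\sigma_0^z$ and the
off-diagonal part of $-H_n$ are entrywise nonnegative. Therefore
\[
\int e^{-|\tau|E}d\nu_n(E)\le\mathcal C(\tau):=\ev{\sigma_0^z\Omega,e^{-|\tau|K}\sigma_0^z\Omega}\le1 .
\]
By Trotter's formula and the zero temperature limit, \eqref{simonlieb} applies to
sets $D$ consisting of world lines of spins. We apply it first to the central
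spin. Its free correlation $e^{-U|\tau|/2}$ has integral $4/U$, and it is coupled
with strength $t_1/2$ to each of the four legs.

We then apply \eqref{simonlieb} to the first $p$ spins of a leg, where $2p+1<n$.
They form the free Majorana chain with matrix $J'=J'_{2p}$. The autocorrelation of
the first spin has integral $2\ev{e_1,|J'|^{-1}e_1}$, and its correlation with the
last spin has integral
\[
2\bigl|\ev{e_1,J'^{-1}e_{2p}}\bigr|=\frac{2\,t_3t_5\cdots t_{2p-1}}{t_2t_4\cdots t_{2p}}
=\frac2{t_1t_{2p+1}\sqrt{\ell_{2p+1}}} .
\]
The last spin is coupled to its outer neighbor with strength $t_{2p+1}/2$, and we
bound the correlations of that neighbor by $1$. The result is
\[
\mathcal C\le e^{-U|\cdot|/2}+f*\mathcal C+\varepsilon_p,\qquad
\varepsilon_p=\frac8{U\sqrt{\ell_{2p+1}}},
\]
with a kernel $f\ge0$. Since $\Delta_{2p}\le\Delta$,
\[
\int f\,d\tau=\frac{8t_1^2}U\ev{e_1,|J'|^{-1}e_1}
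=\frac{16}{\pi U}\int_0^\infty\frac{\Delta_{2p}(\omega)}\omega\,d\omega
\le\frac8U\int\frac{d\mu}{|\lambda|}=:q<1 .
\]
Iteration gives $\int_{-T}^T\mathcal C\,d\tau\le(4/U+2T\varepsilon_p)/(1-q)$.

The sequence $\ell_{2p+1}$ is unbounded. Otherwise $Y_j\le Cj$ and $X_j\ge cj$,
contrary to Lemma~\ref{scales}(i). We let $n\to\infty$, then $\varepsilon_p\to0$,
then $T\to\infty$, and find $\int E^{-1}d\nu<\infty$. Hence
$\mathcal N\le\frac12\int E^{-1}d\nu\int|\lambda|^{-1}d\mu<\infty$, and
Proposition~\ref{criterion} applies.
\end{proof}

\subsection{Graphene and power law bands}

\begin{exam}
Attach the impurity with amplitude $V\ne0$ to one site of the honeycomb lattice
with nearest neighbor hopping, at half filling. Then $\mu$ is $V^2$ times the local
density of states. It is even and satisfies \eqref{pseudo} with $r=1$. By
Theorem~\ref{main} the impurity keeps a local moment for all $U>0$, however large
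$V$ is.
\end{exam}

\begin{exam}
Let $d\mu=\rho_0V^2|\lambda/D|^rd\lambda$ on $[-D,D]$, and let $J_K=8V^2/U$ be the
Schrieffer--Wolff exchange constant. The condition of Theorem~\ref{strong} becomes
$\rho_0J_K<r/2$. This is half of the critical value predicted in \cite{WF} for
small $r$.
\end{exam}

\section{The screened phase}\label{sc}

In this section we show that the exponent $1/2$ in Theorem~\ref{main} cannot be
lowered. We reduce the problem to a bound on $\chi_n(U)=-\partial_h^2E_n(U,0)$ and
obtain this bound from a convergent multiscale expansion. Since the ground state is
simple, $\chi_n$ is real analytic on $\mathbb R$.

\subsection{A Lee--Yang bound}

\begin{lem}\label{ly}
For $U\ge0$ and real $h$ one has $E_n(U,0)-E_n(U,h)\le\chi_n(U)h^2/2$.
\end{lem}

\begin{proof}
For $\varepsilon=\beta/M$ consider
\[
\Tr\prod_{i=1}^Me^{-\varepsilon H_n(0,0)}\,e^{\varepsilon Us_1s_2/4+x_is_1+y_is_2},
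\qquad \operatorname{Re}x_i>0,\quad\operatorname{Re}y_i>0 .
\]
For $U=0$ this is the product of
$e^{-\sum x_i}\det\bigl(I+\prod_ie^{-\varepsilon J_n}e^{2x_i|e_0\rangle\langle e_0|}\bigr)$
and the same expression in the $y_i$. The form $\sum_j(-1)^j|u_j|^2$ is preserved
by $e^{-\varepsilon J_n}$. It is strictly increased by
$e^{2x_i|e_0\rangle\langle e_0|}$, unless this factor fixes $u$. An eigenvector of
the product with eigenvalue $-1$ would therefore satisfy $e^{-\beta J_n}u=-u$,
which is impossible. So the trace does not vanish for $U=0$.

The trace is the Laplace transform of a measure on $\{\pm1\}^{2M}$, and $U$
multiplies this measure by the exponential of a ferromagnetic pair interaction.
Such a factor preserves the absence of zeros in the product of right half-planes
\cite{LS}. By Hurwitz's theorem, the even function
$Z(h)=\Tr e^{-\beta H_n(U,h)}$ has only imaginary zeros $\pm ih_j$. It has
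exponential type, so
\[
\frac{Z(h)}{Z(0)}=\prod_j\Bigl(1+\frac{h^2}{h_j^2}\Bigr)\le\exp\frac{h^2Z''(0)}{2Z(0)} .
\]
Take logarithms, divide by $\beta$ and let $\beta\to\infty$.
\end{proof}

\subsection{Weak interaction}

We recall the standard estimate for one Gaussian Grassmann integration. Consider
fields $\psi(x)$, where $x$ consists of a time $\tau\in\mathbb R$, an index
$a\in\{1,\dots,4\}$ and a number $0$ or $1$ of time derivatives. An
\emph{interaction} is a sum $V=\sum_q\int V_q\,\psi(x_1)\cdots\psi(x_q)$ over even
$q\ge2$, whose kernels are translation invariant measures. We put
\[
\|V\|_R=\sum_qR^q\int e^{\operatorname{diam}\{\tau_1,\dots,\tau_q\}}|V_q| ,
\]
where $\tau_1$ is fixed and the discrete labels are summed.

Let $\mathsf C$ be an antisymmetric translation invariant covariance with
$\int e^{|\tau|}|\mathsf C|\,d\tau\le A$ for all labels. Suppose that it has
\emph{Gram constant} $\Gamma$, meaning that
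$|\Pf(\ev{u_i,u_j}\mathsf C(x_i,x_j))_{i,j\le q}|\le\Gamma^q$ for all real unit
vectors $u_i$. Then $\log\int e^{V(\psi+\psi')}dP_{\mathsf C}(\psi')$ consists of a
constant $e(V)$ per unit time and an interaction $W(V)$. Their parts of order $p$
in $V$ satisfy
\begin{equation}\label{tree}
|e_p|+\|W_p\|_R\le A^{p-1}\|V\|_{R+\Gamma+2}^p ,
\end{equation}
as well as the corresponding multilinear bound.

This follows from the Battle--Brydges--Federbush tree formula, see \cite{GM} and,
for Pfaffians, \cite{GGM}. Indeed, there are $(p-2)!/\prod(d_i-1)!$ trees with
degrees $d_i$. Each tree line costs $A$, and each remaining field costs $R+\Gamma$.
A vertex with $q$ fields thus contributes
\[
\sum_{d\ge1}\frac{q!}{(q-d)!\,(d-1)!}(R+\Gamma)^{q-d}=q(R+\Gamma+1)^{q-1}\le(R+\Gamma+2)^q .
\]
The iteration below, including the treatment of quadratic terms, follows the
scheme explained in \cite{GMR}.

\begin{thm}\label{weak}
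Let $0<r<1/2$. There are $U_0>0$ and $C$ such that $\Phi(U,h)\le Ch^2$ for
$0\le U<U_0$ and all real $h$.
\end{thm}

\begin{proof}
By Lemma~\ref{ly} it suffices to bound $\chi_n(U)$ uniformly in $n$. All constants
below are independent of $n$. Put $d=(1-r)/2>1/4$ and
$G(\tau)=\sgn\tau\int e^{-\lambda|\tau|}d\rho(\lambda)$. The measures $\rho$ have
uniformly bounded supports, and
$\rho([0,\lambda])\le2\lambda g^0(\lambda)\le C\lambda^{2d}$ because
$\Delta_n\ge\Delta$. Hence
\begin{equation}\label{decay}
|G^{(k)}(\tau)|\le C_k(1+|\tau|)^{-2d-k},\qquad\tau\ne0 .
\end{equation}
By the linked cluster theorem, the Taylor series of $E_n(0,0)-E_n(U,h)$ is the
formal series $e(V)$ for the covariance $\delta_{aa'}G$ and the interaction
$V=\frac14\int(Us_1s_2+hs_1+hs_2)\,d\tau$, with $\gamma_0^a$ replaced by
$\psi^a(\tau)$.

\emph{Step 1: decomposition of the covariance.} Let $\zeta$ be smooth and even,
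with $\zeta=0$ on $[-1,1]$ and $\zeta=1$ outside $[-2,2]$. For $L\ge2$ write
\[
G=(1-\zeta)G+\sum_{j\ge0}L^{-2dj}\mathsf C_j(\cdot/L^j),\qquad
\mathsf C_j(\tau)=L^{2dj}G(L^j\tau)\bigl(\zeta(\tau)-\zeta(\tau/L)\bigr).
\]
Splitting $\mathsf C_j$ smoothly into pieces with $|\tau|\sim2^i$ and using
\eqref{decay}, we get
$\int(1+\omega^2)|\widehat{\mathsf C}_j|\,d\omega\le C\sum_{i\ge0}2^{-2di}$. By
Gram's inequality the $\mathsf C_j$ have a Gram constant $\Gamma$ independent of $j$
and $L$. They also have a common constant $A=A(L)$.

The first piece $(1-\zeta)G$ acts only on $V$, which contains no derivatives. It is
the sum of $\sgn\tau\,e^{-|\tau|}$ and a function whose Fourier transform is
$O((1+\omega^2)^{-1})$. The former has Gram constant $1$, because its Pfaffians are
vacuum expectations of products of Majorana operators and contractions. Gram
constants are subadditive, so \eqref{tree} applies to $(1-\zeta)G$. Put
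$R=\Gamma+2$. For small complex $U,h$, integration of this piece produces a bounded
analytic constant $e_*(U,h)$ and an analytic interaction $V_0(U,h)$ with
$\|V_0\|_{2R}\le C(|U|+|h|)$.

\emph{Step 2: one iteration.} Given $V_j$, integrate with $\mathsf C_j$. This gives a
constant $e^{(j)}$ and an interaction $W$. On the ball
$\|V_j\|_{2R}\le\varepsilon:=1/(2A)$, estimate \eqref{tree} shows that
$|e^{(j)}|+\|W\|_R\le2\|V_j\|_{2R}$ and that $V_j\mapsto W$ has Lipschitz constant
$4$. In the quadratic terms of $W$ without derivatives, substitute
\begin{equation}\label{trim}
\psi^a(\tau)\psi^{a'}(\tau')=\psi^a(\tau)\psi^{a'}(\tau)
+\int_\tau^{\tau'}\psi^a(\tau)\,\partial\psi^{a'}(u)\,du .
\end{equation}
This is legitimate since all remaining covariances are smooth. Then replace
$\psi(\tau)$ by $L^{-d}\psi(\tau/L)$, and call the result $V_{j+1}$.

In passing from $\|W\|_R$ to $\|V_{j+1}\|_{2R}$, and for large $L$, the terms with
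$q\ge4$ acquire a factor at most $2^qL^{1-qd}\le16L^{1-4d}$. The quadratic terms
with a derivative acquire at most $8L^{-2d}$. This includes the last term of
\eqref{trim}, because $ue^{u/L}\le2e^u$. The local term in \eqref{trim} acquires at
most $4L^r$. Fix $L$ so large that the first two factors are at most $1/2$ and
$400L^{2r-1}<1$. Then $V_j\mapsto V_{j+1}$ has Lipschitz constant $20L^r$ on the
ball.

For $h=0$, the numbers of fields with $a=1,\dots,4$ in any term are all even or all
odd. Thus $a=a'$ in \eqref{trim}, the local term vanishes, and
$\|V_{j+1}\|_{2R}\le\|V_j\|_{2R}$.

\emph{Step 3: summation over scales.} For a small $U_0$ and complex $|U|<U_0$ we
have $\|V_j(U,0)\|_{2R}\le\varepsilon/2$ for all $j$. By the Lipschitz bound,
$V_0,\dots,V_j$ stay in the ball if in addition $|h|\le c(20L^r)^{-j}$. There
$e^{(j)}$ is analytic and bounded by $2\varepsilon$. By Cauchy's estimate the series
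\begin{equation}\label{series}
\partial_h^2e_*(U,0)+\sum_{j\ge0}L^{-j}\,\partial_h^2e^{(j)}(U,0)
\end{equation}
is dominated by $C\sum_j(400L^{2r-1})^j$. It defines a bounded analytic function
for $|U|<U_0$.

By the addition principle for Gaussian integrals, the partial sum over $j<j_0$ has
the Taylor coefficients of the linked cluster series with covariance
$G(\tau)(1-\zeta(\tau/L^{j_0}))$. Each coefficient is a finite sum of connected
Feynman integrals. For fixed $n$ the function $G$ decays exponentially, so these
integrals converge as $j_0\to\infty$ to those of $G$. Hence \eqref{series} has the
same Taylor series as $\chi_n$, and by analyticity the two agree on $(-U_0,U_0)$.
\end{proof}

\subsection{The phase diagram}

Put $U_c=\inf\{U>0:m(U)>0\}$. By Corollary~\ref{limit}, $m(U)=0$ for $0\le U<U_c$
and $m(U)>0$ for $U>U_c$.

\begin{cor}\label{diagram}
Let $\mu$ satisfy \eqref{pseudo}. Then the following holds.
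\begin{itemize}
\item[\rm(i)] If $0<r<1/2$, then $0<U_c\le8\int|\lambda|^{-1}d\mu$, and
$\chi(U)<\infty$ for small $U$.
\item[\rm(ii)] If $r=1/2$, then $U_c\le8\int|\lambda|^{-1}d\mu$, and
$\chi(U)=\infty$ for all $U\ge0$.
\item[\rm(iii)] If $r>1/2$, then $U_c=0$.
\end{itemize}
In particular, the impurity is screened for some $U>0$ if and only if $r<1/2$.
\end{cor}

\begin{proof}
By Theorems~\ref{main}, \ref{strong} and \ref{weak}, only the last claim of (ii)
remains. For $U=0$ the field is a rank one perturbation of $J_n$ for each spin.
The identity $\pi|x|=\int_0^\infty\log(1+x^2/\omega^2)\,d\omega$ and the
perturbation determinant give, in the limit $n\to\infty$,
\[
\Phi(0,h)=\frac1\pi\int_0^\infty\log\Bigl(1+\frac{h^2}{4(\omega+\Delta(\omega))^2}\Bigr)d\omega .
\]
So $\chi(0)=\frac1{2\pi}\int_0^\infty(\omega+\Delta)^{-2}d\omega$, which diverges for
$r=1/2$ by \eqref{delta}. Since $\chi$ is nondecreasing, the claim follows.
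\end{proof}

\end{document}
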